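\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\veff}{\mathrm{SH}^{\mathrm{veff}}}
\newcommand{\Ro}{{\mathcal R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\re}{r_{\R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
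\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Real polynomial maps between spheres and Wood's obstruction}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wood proved in 1968 that a real polynomial map $S^n\to S^m$ is constant whenever a power of $2$ lies in $(m,n]$. We show by motivic methods that in all other cases every element of $\pi_n(S^m)$ has a real polynomial representative. If moreover $m\geq 2$, every smooth map $S^n\to S^m$ is a limit of polynomial maps.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}

This paper treats the real form of the problem behind \cite{AFH} and \cite{FH}: which elements of $\pi_n(S^m)$ contain a polynomial map? Baum \cite{Baum} represented all stable classes by quadratic maps, which need not preserve unit spheres. For maps that do, Wood \cite[Theorem 2]{Wood} found an obstruction: a polynomial map $S^n\to S^m$ is constant as soon as the interval $(m,n]$ contains a power of $2$. Attention then moved to complex quadrics. There Asok, Fasel and Hopkins \cite{AFH} produced representatives by motivic methods, and Fasel and Hornslien \cite{FH} made one of them explicit. Asok, Bachmann and Hopkins have since announced that every class has a complex polynomial representative \cite[Theorem 3]{ABH2}.

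Complex representatives do not preserve real points, and much less is known in the real case. Wood realized all degrees on odd spheres \cite[Theorem 1]{Wood}. The even spheres were completed only recently, by Qian and Tang \cite[Theorems 1.1 and 1.3]{QT}, who also proved that polynomial self-maps of an even sphere are dense. For $n>m$ the classical examples come from Hopf constructions on orthogonal multiplications. They leave open even the existence of a non-constant map, starting with $S^{48}\to S^{47}$ (see \cite[Chapter 13]{BCR}). We prove that Wood's obstruction is the only one.

\begin{thmintro}\label{thm:main}
Let $m\geq 2$ and $n\geq 1$. If $(m,n]$ contains no power of $2$, then every element of $\pi_n(S^m)$ is represented by a real polynomial map $S^n\to S^m$, and polynomial maps are dense in $C^\infty(S^n,S^m)$.
\end{thmintro}

Together with Wood's theorem, this determines all classes with a real polynomial representative, the case $m=1$ being clear. For $m\geq 2$, the polynomial maps $S^n\to S^m$ are either all constant or dense.

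Let $\Sph^n$ be the real affine quadric $\sum_{i=0}^nx_i^2=1$, and consider
\[
\mathrm{Hom}_{\mathrm{Sch}_\R}(\Sph^n,\Sph^m)\to [\Sph^n,\Sph^m]_{\A^1}\xrightarrow{\re}\pi_n(S^m),
\]
where $\re$ is real realization. For split quadrics the first arrow is onto by affine representability \cite{AHW}. That theorem does not apply here, since $\Sph^m$ contains no affine line and definite quadratic spaces over polynomial rings need not be extended. The first part of the paper provides a substitute.

\begin{thmintro}\label{thm:repr}
Suppose that $m\geq 4$ and that $(m,n]$ contains no power of $2$. Then the real realization of any class in $[\Sph^n,\Sph^m]_{\A^1}$ is represented by a polynomial map.
\end{thmintro}

The proof rests on a strong approximation theorem for $\SO_{m+1}$ over $\R[\Sph^n]$ (Section \ref{sec:rot}), which allows us to remove poles from rational maps. In Section \ref{sec:repr} we combine it with the patching methods of Quillen and Lindel (see \cite{Lam}) and with a modification of bundles on $\Proj^1$ borrowed from Fedorov and Panin \cite{FP}.

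The second part concerns the arrow $\re$. We write $O(S^{4,2})$ for the weakly cellular class of \cite{ABH1}. Roughly, a motivic space is \emph{admissible} if its cobordism motive is built from real quadrics and has the weights of a smooth variety (Definition \ref{def:adm}).

\begin{thmintro}\label{thm:comp}
Let $n\geq 4$ and let $Y\in O(S^{4,2})$ be admissible. The set of elements of $\pi_n(\re Y)$ realized by pointed motivic maps $\Sph^n\to Y$ is a union of cosets of the torsion subgroup.
\end{thmintro}

We prove this in Section \ref{sec:comp} by resolving $Y$ by infinite loop spaces, which is the strategy of \cite{ABH2} over $\C$. Two things change over $\R$. First, Rost motives replace Tate motives, so we need a twisted variant of the Wilson space hypothesis of Hill and Hopkins. We prove this variant directly and do not use the solution of that hypothesis by Bachmann and Hopkins quoted in \cite{ABH2}. Second, the motivic cohomology of $\Sph^n$ differs from its topological counterpart in the relevant range, and the difference disappears only in cobordism. In Section \ref{sec:final} we apply Theorem \ref{thm:comp} to a space that maps to $\Sph^m$ by a motivic Kahn--Priddy map. In contrast with \cite{FH}, we obtain no formulas and no bounds on degrees.

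\subsection*{Conventions}
We work over $\R$. Throughout, $m\geq 2$, the integer $N$ is the power of $2$ with $N\leq m<2N$, and $G=\SO_{m+1}$ is the group of the sum of squares. The hypothesis of Theorem \ref{thm:main} reads $n<2N$. We assume it outside Section \ref{sec:comp}, and we set $R=\R[\Sph^n]$. The reflection in a vector $v$ is $s_v$, and $\nu$ always denotes a sufficiently large integer. We write $Q_d$ for the split affine quadric of dimension $d$, and we set $T=S^{2,1}$ and $M\{a\}=M(a)[2a]$. Motives of pointed spaces are reduced.

\section{Polynomial rotations}\label{sec:rot}

Denominators will be cleared by means of the identity
\begin{equation}\label{eqn:comm}
[g_1,g_2]-1=\big((g_1-1)(g_2-1)-(g_2-1)(g_1-1)\big)g_1^{-1}g_2^{-1}.
\end{equation}

\subsection{Units of a quaternion order}

Let $A$ be either $\R$ or a local $\R$-domain with residue field $\C$. Write $\kappa$ for the residue field of $A$, and use a bar for reduction. Let $\Lambda$ be the $A[\theta]$-algebra with basis $1,i,j,ij$ and relations
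\[
i^2=-1,\qquad j^2=\theta^2-1,\qquad ij=-ji.
\]
The element $w=\theta+j$ has inverse $\theta-j=iwi^{-1}$, and $(wi)^2=-1$. By a \emph{complex point} we mean a closed point of $\Spec\kappa[\theta]$ with residue field $\C$ at which $\theta^2\neq 1$. The fiber of $\Lambda$ at such a point is $M_2(\C)$.

\begin{lem}\label{lem:quat}
Let $x$ be a complex point and let $p\in A[\theta]$ satisfy $p(x)\neq 0$. There is $u\in\Lambda^\times$ such that $u\equiv 1 \bmod p$ and $u(x)$ is not scalar.
\end{lem}

\begin{proof}
We first show that evaluation $\Lambda^\times\to\PGL_2(\C)^r$ at $r$ distinct complex points is onto. Its image contains the images of the connected groups $\kappa[i]^\times$ and $\kappa[wi]^\times$. We have
\[
wi=\theta i-ij,\qquad [i,wi]=2j,\qquad [i,j]=2ij,\qquad [j,ij]=-2(\theta^2-1)i.
\]
So $i$ and $wi$ generate, as a Lie algebra over $\kappa$, all pure quaternions with coefficients in $\kappa[\theta]$. The claim follows.

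Call $p$ \emph{accessible} if $p(x)\neq0$ and the lemma holds for $p$. Since $\PGL_2(\C)$ is simple, the units congruent to $1$ modulo $p$ then take all values in $\PGL_2(\C)$ at $x$. By \eqref{eqn:comm}, products of accessible elements are accessible. Taking a commutator with a unit congruent to $1$ modulo $q^\nu$, we also obtain:
\begin{itemize}
\item[($*$)] if $q$ is accessible, and $\omega\in\Lambda[1/q]^\times$ is scalar modulo $p$ but not at $x$, then $p$ is accessible.
\end{itemize}
Call $q\in A[\theta]$ \emph{special} if its leading coefficient is a unit, $\bar q$ is separable with roots at complex points other than $x$, and $\Lambda/q$ is a matrix algebra. Let $\omega=(\theta^d+c)+pi$ with $d>\deg p$ and $c\in\R$ general. Its norm $q=(\theta^d+c)^2+p^2$ is special, as $-1$ is a square modulo $q$. By ($*$), it suffices to treat special $p$. If $A=\R$, the first paragraph does this.

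Suppose that $\kappa=\C$. We argue by induction on $d=\deg p$, the case $d=0$ being clear. Set $D=A[\theta]/p$ and identify $\Lambda/p$ with $M_2(D)$. Choose $e\in D^2$ which is an eigenvector of $w$ at each root $c$ of $\bar p$, with eigenvalue $w_c$ say. Then $ie$ has eigenvalue $w_c^{-1}\neq w_c$, and $w_c+w_c^{-1}=2c$. By interpolation and Nakayama's lemma, $\omega\mapsto\omega e$ is an isomorphism
\[
L:=\{f(w)+g(w)i \mid f,g\in A[w],\ \deg f,\deg g<d\}\longrightarrow D^2.
\]
The norm $f(w)f(w^{-1})+g(w)g(w^{-1})$ of an element of $L$ has degree $<d$ in $\theta$. Fix a general $f_0\in\C[w]$ of degree $d-1$. Its norm is separable of degree $d-1$, and does not vanish at $x$, at $\pm1$ or at the roots of $\bar p$.

Let $u\in\Lambda^\times$ be scalar at the roots of $\bar p$. There are $\omega\in L$ and $\mu\in D^\times$ with $\bar\omega=f_0(w)$ and $\omega e=\mu ue$. The norm $q$ of $\omega$ is comaximal with $p$. It is special of degree $d-1$, because $\omega$ is an element of rank one in the Azumaya algebra $\Lambda/q$ over a semilocal ring. The element $u^{-1}\omega\in\Lambda[1/q]^\times$ stabilizes the line $De$, and its value in $\PGL_2(\C)$ at $x$ can be prescribed through the choice of $u$. The stabilizer of $De$ in $\mathrm{GL}_2(D)$ is metabelian. So a suitable double commutator of four such elements is $1$ modulo $p$ and is not scalar at $x$. We conclude by ($*$) and induction.
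\end{proof}

\subsection{Congruence subgroups}

Fix an orthogonal complex structure $J$ on $\R^N$. Let $B\supset A$ be a domain and let $v=(\theta,v')\in B\oplus B^N$ be a unit vector with $\theta^2\neq1$. The matrix $\iota$ with columns $(1,0)$, $(0,v')$, $(0,Jv')$ satisfies $\iota^t\iota=\mathrm{diag}(1,1-\theta^2,1-\theta^2)$, which is the norm form on the span of $i,j,ij$. For $u\in\Lambda^\times$ congruent to $1$ modulo $(1-\theta^2)p$, we therefore get
\begin{equation}\label{eqn:seed}
g=1+\iota(\Ad u-1)(\iota^t\iota)^{-1}\iota^t\in\SO_{N+1}(B),\qquad g^{\pm1}-1\in p\,\iota M_3(A[\theta])\iota^t.
\end{equation}
We will use that $\SO_{N+1}$ has trivial center and is simple. In particular, two non-trivial elements of $\SO_{N+1}(\C)$ fail to commute once one of them is conjugated by a suitable real rotation.

\begin{lem}\label{lem:cong}
Let $B$ be an $\R$-domain generated by the coordinates of finitely many unit vectors of $B^{N+1}$. Let $x$ be a non-real closed point and let $h\in B$ satisfy $h(x)\neq 0$. There is $g\in\SO_{N+1}(B)$ with $g\equiv1\bmod h$ and $g(x)\neq1$.
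\end{lem}

\begin{proof}
By \eqref{eqn:comm}, the set of $h$ for which the conclusion holds is closed under products. Rotating the given vectors, we find generators $\theta_1,\ldots,\theta_r$ of $B$ which are first coordinates of unit vectors, with $\theta_l(x)^2\neq1$ and $\theta_1(x)\notin\R$. We treat $h\in B_l:=\R[\theta_1,\ldots,\theta_l]$ by induction on $l$. Apply Lemma \ref{lem:quat} and \eqref{eqn:seed} to the local ring $A$ of $B_{l-1}$ at $x$. This gives $a\in B_{l-1}$ with $a(x)\neq0$, and $g_1\in\SO_{N+1}(B_a)$ with $g_1\equiv 1\bmod h$ and $g_1(x)\neq1$. By induction there is $g_2\in\SO_{N+1}(B)$, congruent to $1$ modulo $a^\nu$, which does not commute with $g_1$ at $x$. Take $g=[g_1,g_2]$.
\end{proof}

\begin{prop}\label{prop:generate}
The algebra $R$ is generated by the entries of commutators in $\SO_{N+1}(R)$. In particular, Lemma \ref{lem:cong} applies to $R$.
\end{prop}

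\begin{proof}
The statement passes to quotients, so let $n=2N-1$, with coordinates $(y,z)\in\A^N\times\A^N$. The subalgebra $R'$ generated by these entries is stable under $\SO(2N)$. It is a sum of spaces of spherical harmonics, hence is determined by its uniform closure. By Stone--Weierstrass, $R'$ is $\R$, the even subalgebra $R^{\mathrm{ev}}$, or $R$.

By Pfister's theorem there is a matrix $S(y)\in M_N(\R(y))$ with $S^tS=|y|^2$. We may take it homogeneous, with a denominator $h(y)$ of even degree $2d$. Choose a general complex point $x$. The coordinates of the unit vectors $s_y(e_a)$ generate the algebra $\R[y_ay_b/|y|^2]$, which contains $h/|y|^{2d}$. So Lemma \ref{lem:cong} gives $g_1$ with $g_1(x)\neq1$ and
\[
g_1^{\pm1}-1\in h^4|y|^{-2\nu}M_{N+1}(R).
\]
Next apply Lemma \ref{lem:quat} and \eqref{eqn:seed}, with $A=\R$, to the unit vector $(1-2|y|^2,2S(y)z)$. We get $g_2$, not commuting with $g_1$ at $x$, with
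\[
g_2^{\pm1}-1\in h^{-2}|y|^{4\nu+2}M_{N+1}(R).
\]
By \eqref{eqn:comm}, $[g_1,g_2]$ is polynomial and congruent to $1$ modulo $|y|^2$. It is not $1$ at $x$. Its commutator with a suitable real rotation has the same properties, so $R'\neq\R$.

Suppose that $R'=R^{\mathrm{ev}}$, so that Lemma \ref{lem:cong} applies to $R^{\mathrm{ev}}$. Let $\gamma$ be the rotation of a coordinate plane by $(1+iy_1)/(1-iy_1)$. Let $g\neq1$ be a commutator of two elements congruent to $1$ modulo $(1+y_1^2)^2$. Both $g$ and $\gamma g\gamma^{-1}$ are commutators in $\SO_{N+1}(R)$, hence even. As $\gamma(-y)=\gamma(y)^{-1}$, it follows that $\gamma^2$ commutes with $g$. The same holds for all real conjugates of $g$, which is absurd.
\end{proof}

\subsection{Two approximation theorems}

If $b\in R$ has no real zero, let $G(R_b)^0\subset G(R_b)$ be the subgroup of elements whose restriction to $S^n$ is null-homotopic. It contains all commutators. Let $\mathfrak g$ be the Lie algebra of $G$.

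\begin{lem}\label{lem:module}
An additive subgroup of $\mathfrak g\otimes M$, where $M$ is an $R$-module, which is stable under $G(R)^0$ and $\mathrm O(m+1)$ is stable under $\mathrm{End}(\mathfrak g)\otimes R$.
\end{lem}

\begin{proof}
The elements $\Ad g-1$ with $g\in\SO(m+1)$ generate a path-connected additive group, that is, a vector space. It contains $1$, by averaging. As $\mathfrak g$ is absolutely irreducible under $\mathrm O(m+1)$, the ring generated by our operators contains $\mathrm{End}(\mathfrak g)$. It therefore contains the entries of $\Ad g$ for $g\in G(R)^0$. These generate $R$ by Proposition \ref{prop:generate}, since $\Ad$ is a closed embedding on $\SO_{N+1}$.
\end{proof}

The next argument follows \cite[\S 5]{QT}.

\begin{prop}\label{prop:weier}
The group $G(R)^0$ is dense in the identity component of $C^\infty(S^n,\SO(m+1))$.
\end{prop}

\begin{proof}
Consider the $\xi\in C^\infty(S^n,\mathfrak g)$ such that $\exp(\R\xi)$ lies in the closure of $G(R)^0$. By Trotter's formula they form a closed vector space. It contains $\mathfrak g$, hence $\mathfrak g\otimes R$ by Lemma \ref{lem:module}, hence everything. Exponentials generate the identity component.
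\end{proof}

Suppose now that $m\geq4$. Over an $\R$-algebra $S$ in which $-1$ is a sum of three squares, $G$ contains $\gm^2$. Let $\EO(S)\subset G(S)$ be generated by the unipotent radicals of two opposite proper parabolic subgroups. This subgroup is normal and independent of the choice \cite{PS}. We will use the following theorem of Stavrova \cite{Sta}:
\begin{equation}\label{eqn:stavrova}
\text{if $S$ is regular, $g\in G(S[\lambda])$ and $g(0)=1$, then $g\in\EO(S[\lambda])$.}
\end{equation}

\begin{prop}\label{prop:strong}
Let $b=1+|w|^2$ with $w\in R^3$, and let $\hat R$ be the $b$-adic completion of $R$. Then $\EO(\hat R_b)\subset G(\hat R)\cdot G(R_b)^0$.
\end{prop}

\begin{proof}
For $l\geq 1$, consider the $\xi\in\mathfrak g\otimes R/b$ such that $1+b^l\xi$ is the reduction modulo $b^{l+1}$ of an element of $G(R)^0$. By Lemma \ref{lem:module} they form $\mathfrak g\otimes\mathfrak a$ for an ideal $\mathfrak a\subset R/b$. Let $x$ be a closed point of $R/b$. Let $g_1\equiv1+b^l\xi_0$ be the rotation of a coordinate plane by $(1+ib^l)/(1-ib^l)$. By Lemma \ref{lem:cong} there is $g_2\in G(R)$, congruent to $1$ modulo $(1+b^{2l})^2$, such that $g_2(x)$ does not fix $\xi_0$. Then $[g_1,g_2]\in G(R)^0$ has leading term $\xi_0-\Ad(g_2)\xi_0$, which is not zero at $x$. Hence $\mathfrak a=R/b$.

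It follows that the closure $\mathcal K$ of $G(R_b)^0$ in $G(\hat R_b)$ contains the open subgroup $\mathcal U=\ker(G(\hat R)\to G(R/b))$. Thus $\mathcal K=\mathcal U\cdot G(R_b)^0$. Now let $u=e_0+w\in R^{m+1}$ and $\gamma=s_us_{e_0}$. Scaling $w$ to $0$ shows that $\gamma\in G(R_b)^0$. Let $\sigma=\sqrt{1-b}\in\hat R$. The isotropic vectors $\sigma e_0\pm w$ are eigenvectors of $\gamma$, with eigenvalues $-(b/(1+\sigma)^2)^{\pm1}$ in some order. So $\gamma$ and $\gamma^{-1}$ contract the unipotent radicals of the stabilizers of these two lines. Each element of these radicals is thus conjugated into $\mathcal U$ by a power of $\gamma$, and $\EO(\hat R_b)\subset\mathcal K$.
\end{proof}

\section{From motivic maps to polynomial maps}\label{sec:repr}

In this section $m\geq4$. Let $V=\R^{m+1}\perp\R h_0$, where $h_0$ has norm $-1$. Let $H\subset V$ be the quadric of vectors of norm $-1$. Let $H'\subset V\times V$ be the variety of orthogonal pairs $(h,v)$ of norms $-1$ and $1$. The fiber of $H'\to H$ over $h_0$ is $\Sph^m$.

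\subsection{Two $\A^1$-naive varieties}

Let $Y$ be $H$ or $H'$. It is affine, rational and homogeneous under $\SO(V)$, so it is covered by open subsets of affine spaces. The stabilizers are anisotropic, and the results of \cite{AHW} on homogeneous spaces do not apply.

\begin{lem}\label{lem:transport}
Let $A$ be a reduced $\R$-algebra, $h\in Y(A[t])$ and $y\in Y(A)$. There is $h'\in Y(A[t])$ with $h'(0)=y$, such that $h'\equiv h$ modulo every ideal of $A$ modulo which $y\equiv h(0)$.
\end{lem}

\begin{proof}
Rotations of the form $s_{v+v'}s_v$ provide a function $\beta$ on $Y\times Y$, equal to $1$ on the diagonal, and a morphism $\gamma\colon\{\beta\neq0\}\to\SO(V)$ with $\gamma(y,y')y=y'$ and $\gamma(y,y)=1$. Evaluate both at $(h(0),y)$ and set
\[
h'(t)=y+\gamma\cdot\big(h(\beta^\nu t)-h(0)\big).
\]
This has no denominators. It equals $\gamma\, h(\beta^\nu t)$ where $\beta\neq0$, and $y$ where $\beta=0$.
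\end{proof}

The local step in the next proof is Lindel's method. A similar approximation is used by Banecki \cite{Ban}.

\begin{lem}\label{lem:tame}
Let $A$ be a smooth $\R$-algebra and $h\in Y(A[t])$. There are a morphism $\Psi\colon Y\times\A^r\to Y$ and $v\in A[t]^r$ with $h=\Psi(h(0),v)$.
\end{lem}

\begin{proof}
Let $A'$ be the local ring of $A$ at a maximal ideal $\mathfrak m$, and let $L$ be its fraction field. We claim that over $A'$ we have $h=\Xi(v_0)$, for some
\begin{equation}\label{eqn:family}
\Xi\in Y(\R[v][1/c][t]),\qquad c\in\R[v]=\R[v_1,\ldots,v_r],
\end{equation}
and some $v_0\in A'^r$ with $c(v_0)$ invertible.

First work over $L$. By Harder's theorem \cite[Chapter VII]{Lam}, the orthogonal complement of $h$ is extended from $L$. So $h=g\cdot h(0)$ with $g\in\SO(V)(L[t])$ and $g(0)=1$. The element $g$ lifts to the spin group, which is isotropic. By the theorem of Soul\'e and Margaux (\cite{Mar}, \cite[\S3]{Sta14}), $g$ is a product of $L[t]$-points of two opposite unipotent radicals, which we take to be defined over $\R$. Use as parameters the coefficients of these factors and the coordinates of $h(0)$ in a chart. This proves the claim with $v_0\in L^r$.

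Choose $0\neq b\in A'$ such that $v_0$ and $c(v_0)^{-1}$ are defined over $A'_b$. By Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK}, after replacing $b$ by a multiple, $A'$ is essentially \'etale over a local ring $A_0\ni b$ of an affine space, with $A_0/b=A'/b$. For new variables $u$, the coefficients of $\Xi(v_0+b^\nu u)$ lie in the local ring $B=A'[u]_{(\mathfrak m,u)}$. Write $v_0=v_0'+b^\nu\eta$ with $v_0'\in A_0^r$ and $\eta\in A'^r$, and put $u'=u+\eta$. The same coefficients lie in the fraction field of $A_0[u']$. As $B$ is faithfully flat over a local ring of $A_0[u']$, they lie in that local ring. Specializing $u'$ to $\eta$ gives back $h$, and the claim is proved. Adding a variable for a common denominator, we may assume that $v_0\in A^r$.

Write $y\to y'$ if $y'=\Psi(y,v)$ for some $\Psi$ and $v$. This relation is transitive and compatible with substitutions. Hence the $a\in A$ such that $h(t)\to h(t+as)$ over $A[t,s]$ form an ideal $I$. Apply Lemma \ref{lem:transport} to $s\mapsto\Xi(v,t+s)$ and the tautological point $y$ of $Y$. We get $\Phi(y,v,t,s)\in Y$, defined for $c(v)\neq0$, with $\Phi(y,v,t,0)=y$ and $\Phi(\Xi(v,t),v,t,s)=\Xi(v,t+s)$. Then $\Phi(y,v,t,c^\nu s)$ is defined everywhere. Substituting $y=h(t)$ and $v=v_0$ shows that $I\not\subset\mathfrak m$. So $1\in I$, which proves the lemma.
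\end{proof}

\begin{prop}\label{prop:naive}
For a smooth affine scheme $U$, every class in $[U,Y]_{\A^1}$ is represented by a morphism, and two morphisms in the same class are joined by a morphism $U\times\A^1\to Y$.
\end{prop}

\begin{proof}
Set $F(A)=Y(A[\Delta^\bullet])$. We show that $F(B)\to F(A)$ is a Kan fibration for any surjection $B\to A$ of smooth algebras, including $A=0$. Identify a horn with the union of the hyperplanes $t_i=0$. Let $\bar x\in Y(A[t_1,\ldots,t_d])$, and let $y_i$ be compatible lifts on these hyperplanes. The point $\bar x(0)$ lifts, so Lemma \ref{lem:tame} applied to $\lambda\mapsto\bar x(\lambda t)$ gives some lift $x$ of $\bar x$. For $i=1,\ldots,d$ in turn, apply Lemma \ref{lem:transport} in the variable $t_i$ to make $x$ equal to $y_i$ on $t_i=0$. This changes $x$ neither over $A$ nor on the earlier hyperplanes.

By \cite[Proposition 2.1.3]{AHW}, it remains to show the following. If $A\to S$ is an \'etale map of smooth algebras and $A/b=S/b$, then $F(A)$ is the homotopy pullback of $F(A_b)\to F(S_b)\leftarrow F(S)$. We may assume that $A$ is a domain and $b\neq0$. Write $S=A[x]/I$, where $x$ is a tuple of variables. The map $F(A_b)\to F(A_b[x])$ is an equivalence and $F(A_b[x])\to F(S_b)$ is a fibration. As $Y$ is affine, the homotopy pullback is $F(D)$, where
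\[
D=A_b[x]\times_{S_b}S=\bigcup_l A[x][I/b^l].
\]
Choose a tuple $a_l$ in $A$ congruent to $x$ in $S/b^l$. Then $A[x][I/b^l]$ is the polynomial ring $A[(x-a_l)/b^l]$. Hence $F(A)\to F(D)$ is an equivalence.
\end{proof}

\subsection{Quadratic spaces over $\Sph^n\times\A^1$}

We view $G$-torsors as oriented quadratic spaces, and call their sections \emph{frames}. A torsor over $R[t]$ with a frame at $t=0$ has a continuous frame on $S^n\times\R$ extending it, unique up to homotopy. We call this the \emph{topological frame}.

\begin{prop}\label{prop:invariance}
Let $\mathcal E$ be a Zariski locally trivial $G$-torsor over $R[t]$ with a frame at $t=0$. Then $\mathcal E(1)$ has a frame over $R$ which is homotopic on $S^n$ to the topological frame.
\end{prop}

\begin{proof}
Since $G_\C$ is split, the given frame extends to a frame $\chi$ of $\mathcal E$ over $R_\C[t]$ \cite[\S3.3]{AHW}. Let $\tau=2\zeta/(1+\zeta^2)$. Using $\chi(\tau)$, glue $\mathcal E(\tau)$ on $\Proj^1_R\smallsetminus\{\zeta^2=-1\}$ to the trivial torsor on $\Proj^1_{R_\C}\smallsetminus\{-i\}$. We obtain a torsor $\mathcal F=\mathcal F_\chi$ on $\Proj^1_R$ with $\mathcal F(0)=\mathcal E(0)$ and $\mathcal F(1)=\mathcal E(1)$.

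Call $z\in R$ \emph{neutral} if $\mathcal F(z)$ has a frame homotopic to the topological one. Let $I$ be the set of $a\in R$ such that $z+as$ is neutral for all neutral $z$ and all $s\in R$. This is an ideal, and $0$ is neutral. So it suffices to show that $I$ lies in no maximal ideal $\mathfrak m$. Set $\kappa=R/\mathfrak m$ and $S=R[w_1,w_2,w_3]/(1+|w|^2)$.

\emph{Local frames.} By Harder's theorem, the frame at $t=0$ extends to a frame of $\mathcal E$ over $\kappa[t]$. By \eqref{eqn:stavrova} it differs from $\chi$ by an element of $\EO((\kappa\otimes\C)[t])$. Lifting this element, we find $e\in\EO(R_\C[t])$ such that $\chi e^{-1}$ is defined over $\kappa[t]$ modulo $\mathfrak m$. Then $\mathcal F_{\chi e^{-1}}$ is trivial on $\Proj^1_\kappa$. Its underlying vector bundle is therefore trivial on $\Proj^1_{R_a}$ for some $a\notin\mathfrak m$. The quadratic form is then constant along $\Proj^1$, and $\mathcal F_{\chi e^{-1}}$ has a frame $\phi$ over $\Proj^1_{R_a}$.

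Regard $\phi$ as a frame of $\mathcal F$ away from $\zeta^2=-1$. In the completion along this divisor we have $\phi=\chi(\tau)e(\tau)^{-1}k$ with $k$ regular. So $\phi\cdot k^{-1}e(\tau)k$ is a regular frame of $\mathcal F$ there. Over $S_a$, write $k^{-1}e(\tau)k$ as a product of points of two unipotent radicals defined over $S$, and approximate the factors. We obtain
\[
\epsilon\in\EO\big(S_a[\zeta,(1+\zeta^2)^{-1}]\big)
\]
such that $\phi\epsilon$ is a frame of $\mathcal F$ over all of $S_a[\zeta]$. Scaling the factors gives a polynomial family $\epsilon_\lambda$ with $\epsilon_0=1$ and $\epsilon_1=\epsilon$.

\emph{Patching.} Put $\zeta'=\zeta+u$ and $b=(1+\zeta^2)(1+\zeta'^2)$. Consider the isometries
\[
\psi_\lambda=(\phi\epsilon_\lambda)(\zeta')\circ(\phi\epsilon_\lambda)(\zeta)^{-1}\colon\mathcal F(\zeta)\to\mathcal F(\zeta').
\]
They are the identity for $u=0$, so the substitution $u=a^\nu s$ clears $a$ from their denominators. After it, $\psi_\lambda$ is defined over $S[\lambda,\zeta,s]_b$, while $\psi_0$ is defined over $R[\zeta,s]_b$ and $\psi_1$ over $S[\zeta,s]$.

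Specialize $\zeta$ to a neutral $z$, with frame $\sigma$, and $s$ to an element of $R$. Let $z'=z+a^\nu s$. Now $b=1+z^2+z'^2+(zz')^2$, so Hensel's lemma gives an $R$-algebra map $S\to\hat R$. By \eqref{eqn:stavrova}, $\sigma^{-1}\psi_1^{-1}\psi_0\sigma\in\EO(\hat R_b)$. By Proposition \ref{prop:strong} this element is $k'g$, with $k'\in G(\hat R)$ and $g\in G(R_b)^0$. The frame $\psi_0\sigma g^{-1}=\psi_1\sigma k'$ of $\mathcal F(z')$ is defined over $R_b$ and over $\hat R$, hence over $R$. On $S^n$ it is homotopic to $\psi_0\sigma$, and scaling $s$ to $0$ shows that the latter is homotopic to the topological frame. Thus $a^\nu\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:repr}]
Let $\xi\in[\Sph^n,\Sph^m]_{\A^1}$. By Proposition \ref{prop:naive}, its image in $[\Sph^n,H']_{\A^1}$ is represented by a morphism $(h_1,v)$, and there is $h\in H(R[t])$ joining $h_0$ to $h_1$. The space $\mathcal E=h^\perp$ is locally trivial by Witt's theorem. We have $\mathcal E(0)=R^{m+1}$, and $v$ is a unit vector of $\mathcal E(1)$. The coordinates of $v$ in the frame of Proposition \ref{prop:invariance} form a polynomial map $f\colon\Sph^n\to\Sph^m$. The topological frame gives a homotopy from $(h_0,f)$ to $(h_1,v)$ in $H'(\R)$. The components of $H(\R)$ are contractible, so $S^m\to H'(\R)$ is an equivalence onto a component. Hence $f$ represents $\re\xi$.
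\end{proof}

\section{A comparison theorem for real spheres}\label{sec:comp}

We use the following results of \cite[Theorem 1 and \S3]{ABH1}, for $a>b$. The class $O(S^{a,b})$ is closed under colimits, cofiber extensions and smashing with any pointed space. It contains the total space of a fibration whose base and fiber belong to it. It contains $\Omega^\infty E$ for $E\in\Sigma^{a,b}\veff$. A $c$-connected space $Z\in O(S^{4,2})$, with $c\geq1$, lies in $O(S^{c+3,2})$, so the Freudenthal theorem gives:
\begin{equation}\label{eqn:freud}
\text{the fiber of $Z\to\Omega^\infty\Sigma^\infty Z$ is $(c+1)$-connected.}
\end{equation}
A spectrum lies in $\Sigma^{a,b}\veff$ if and only if it is $b$-effective and $(a-b)$-connective, and effective covers $f_b$ preserve connectivity \cite{Bac17}. Finally, $\re$ preserves colimits and finite products. Hence it preserves connectivity, and fiber sequences with connected base.

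\subsection{Basics on real quadrics}

Let $P_d$ be the projective quadric of a sum of $d$ squares. Let $\Ro_j$ be the Rost motive of $P_{2^j}$, so that $\Ro_1=M(\Spec\C)$. We recall its properties from \cite{Rost} and \cite{KM}. Over $\C$ it becomes $\Z\oplus\Z\{2^{j-1}-1\}$, and the two eigenvalues of any endomorphism of $\Ro_j$ are congruent modulo $2$. For $i\leq j$ we have $\Ro_i\otimes\Ro_j=\Ro_i\oplus\Ro_i\{2^{j-1}-1\}$. For $d\leq2^j$, the motive of $P_d$ is a sum of motives $\Ro_i\{a\}$ with $i\leq j$ and $a\geq0$. For $d=2^j\geq4$,
\begin{equation}\label{eqn:rost}
M(P_d)=\bigoplus_{a=0}^{d/2-1}\Ro_j\{a\},\qquad M(P_{d-1})=\bigoplus_{a=0}^{d/2-2}\Ro_j\{a\}.
\end{equation}
Let $z_0$ be the antipode of the base point of $\Sph^{d-1}$. Let $\Theta_d$ be the cofiber of the collapse $\Sph^{d-1}\to\Sph^{d-1}/(\Sph^{d-1}\smallsetminus z_0)\simeq T^{d-1}$. Note that $\re\Theta_d$ is contractible.

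\begin{lem}\label{lem:pfister}
Let $d=2^j\geq4$. Then $\Sph^{d-1}\in O(S^{d-1,d/2})$ and $\Theta_d\in O(S^{4,2})$. After localization at any prime, $M(\Theta_d)$ is a summand of a sum of motives $\Ro_i\{a\}$ with $a\geq2$, and $\MGL\wedge\Theta_d$ is a summand of $\MGL\wedge T\wedge (P_d)_+$.
\end{lem}

\begin{proof}
Set $Z=\Sph^{d-1}$ and let $\bar Z$ be its projective closure. Let $U$ be the smooth scheme of linear isomorphisms $Z\to Q_{d-1}$ preserving base points. Let $\check U$ be its \v Cech nerve and $\tilde U$ the cofiber of $\check U_+\to S^0$. The space $\check U_+\wedge Z$ is a colimit of spaces $U^l_+\wedge Q_{d-1}$, so it lies in $O(S^{d-1,d/2})$.

An isotropic Pfister form is hyperbolic. So $\tilde U$ has contractible stalk at any henselian local ring over whose residue field $P_d$ has a point. All points of $\bar Z\smallsetminus Z=P_d$ have such a residue field. So do all points of $\bar Z\smallsetminus z_0$ outside the stereographic chart $\A^{d-1}$, since they form a line bundle over $P_{d-1}$. Hence
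\[
\tilde U\wedge(Z\smallsetminus z_0)\simeq\tilde U\wedge(\bar Z\smallsetminus z_0)\simeq\tilde U\wedge\A^{d-1}\simeq *,
\]
and $\tilde U\wedge Z\simeq\tilde U\wedge T^{d-1}$. This proves the first claim. The second follows from the cofiber sequence $T^{d-1}\to\Theta_d\to\Sigma Z$.

The same geometry gives a triangle $M(P_{d-1})\{1\}\xrightarrow{\varphi}M(P_d)\{1\}\to M(\Theta_d)$, and likewise for $\MGL$. Over $\C$ the third term is $\Z\{d/2\}\oplus\Z\{d-1\}$. At odd primes $M(\Theta_d)$ is a summand of $\Ro_1\otimes M(\Theta_d)$, so it has the required form and $\varphi$ splits. At $2$, project $\varphi$ to the first $d/2-1$ summands in \eqref{eqn:rost}. Over $\C$ the resulting endomorphism is diagonal, and invertible on $\Z\{a\}$ for $a<d/2$. It is invertible on the other Tate summands by the congruence of eigenvalues. By Rost nilpotence it is invertible over $\R$. So $\varphi$ is split injective with cokernel $\Ro_j\{d/2\}$. Splittings of pure motives lift to $\MGL$ by \cite{VY}.
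\end{proof}

\begin{lem}\label{lem:join}
For $d$ even and $r\geq0$, there is a motivic map $\Sigma\Sph^{d-1}\wedge\Sph^r\to\Sph^{d+r}$ whose real realization is an equivalence.
\end{lem}

\begin{proof}
Write $\Sph^2\subset\C\oplus\R$, and map $\Sph^2\times\Sph^{d-1}\times\Sph^r$ to $\Sph^{d+r}$ by $((a,s),y,z)\mapsto(ay,sz)$. By Lemma \ref{lem:pfister}, $\Sph^3$ is $\A^1$-connected. The Hopf map therefore provides a motivic path in $\Sph^2$ from $(1,0)$ to $(0,1)$. This path defines a map from the join $\Sph^{d-1}*\Sph^r$. Since $S^2$ is simply connected, its realization is homotopic to the usual homeomorphism.
\end{proof}

\subsection{Admissible spaces}

Fix $n\geq4$ and $q=n+1$. For a prime $p$, let $\mathcal D$ be the quotient of the category of effective $\MGL_{(p)}$-modules by the $q$-effective ones. We identify its objects with the effective modules $M$ such that $f_qM=0$. For an effective spectrum or a pointed space $E$, let $[E]\in\mathcal D$ be the image of $\MGL_{(p)}\wedge E$.

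The compact objects of $\mathcal D$ carry a bounded weight structure whose heart is generated by the smooth projective varieties \cite[\S\S4.3, 8.1]{Bon}. We normalize it so that $\Sigma$ raises weights. By resolution of singularities, $[V_+]$ has weights $\leq0$ for every smooth $V$.

Below, $P$ denotes a point or a smooth projective quadric over $\R$. Let $\mathcal T\subset\mathcal D$ be the thick subcategory generated by the $[T^a\wedge P_+]$ with $a\geq2$. It inherits the weight structure, and its heart consists of the summands of finite sums of these generators.

\begin{defn}\label{def:adm}
We call $E$ \emph{admissible} if, for every $p$, the object $[E]$ lies in $\mathcal T$ and has weights $\leq0$.
\end{defn}

Let $\mathcal Q(a)$ be the thick subcategory of $p$-local motives generated by the $M(P)\{a'\}$ with $a'\geq a$. We have $\mathcal Q(a)\otimes\mathcal Q(a')\subset\mathcal Q(a+a')$. Modulo $q$-effective modules, $\MGL$ is a finite extension of Tate twists of $H\Z$, and $H\Z$ is a finite Koszul complex on $\MGL$ \cite{Hoy}. Hence
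\begin{equation}\label{eqn:criterion}
[E]\in\mathcal T\quad\text{if $M(E)$ lies in $\mathcal Q(2)$ modulo $q$-effective motives.}
\end{equation}
It follows that admissibility is preserved by retracts, extensions, desuspension and smash products, and by smashing with $\Sph^r$. By Lemma \ref{lem:pfister}, $\Theta_d$ is admissible for $d=2^j\geq4$, and hence so is $\Sph^{d-1}$.

\begin{lem}\label{lem:EM}
Let $F\to Z\to B$ be a fiber sequence with $B\in O(S^{4,2})$. If $[Z]$ and $[B]$ lie in $\mathcal T$, so does $[F]$. If in addition they have weights $\leq0$, so does $[F]$.
\end{lem}

\begin{proof}
The Eilenberg--Moore tower under $\Sigma^\infty F_+$ has layers $\Sigma^{-s}Z_+\wedge B^{\wedge s}$. As $B$ is simply connected, the maps from $\Sigma^\infty F_+$ to its stages become arbitrarily connective. This is classical on Nisnevich stalks, and it survives motivic stabilization and passage to $\mathcal D$. In $\mathcal D$ the layers vanish for $2s\geq q$. So $[F]$ is a finite extension of $[Z]$ and of the layers with $s\geq1$.
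\end{proof}

\begin{lem}\label{lem:sym}
For $M=M(P)\{a\}[s]$ with $a\geq2$ and $s\geq0$, we have $[\Omega^\infty M]\in\mathcal T$.
\end{lem}

\begin{proof}
We use Voevodsky's symmetric powers $S^d$ of connective effective motives \cite[\S\S2--3]{Voe}. They have the following properties.
\begin{itemize}
\item The motive of $\Omega^\infty M$ is $\bigoplus_{d\geq1}S^dM$.
\item A cofiber sequence $M'\to M\to M''$ filters $S^dM$ with quotients $S^iM'\otimes S^{d-i}M''$.
\item If $d=\sum d_lp^l$ in base $p$, then $S^dM$ is $p$-locally a summand of $\bigotimes_l((S^p)^{\circ l}M)^{\otimes d_l}$.
\item $S^dM^c(V)=M^c(\Sym^dV)$ for $V$ quasi-projective.
\end{itemize}
Singular varieties cause no difficulty here: a cdh equivalence of projective simplicial schemes is detected on field-valued points, so $\Sym^d$ preserves it.

By \eqref{eqn:criterion}, it suffices to show that $S^p$ sends connective objects of $\mathcal Q(a)$ to $\mathcal Q(a+1)$ for $a\geq2$. In the filtration of $S^p$ the mixed terms lie in $\mathcal Q(pa)$. So it suffices to treat the generators $M^c(P\times\A^a)$.

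For odd $p$, membership in $\mathcal Q(a+1)$ can be tested over $\C$, where $M(P)$ is Tate. Now $S^p(\Z\{a\})$ is a summand of $M^c(\A^a\times(\A^{a(p-1)}/\mu_p))$. The second factor is a toric cone, so its compactly supported motive is Tate and $1$-effective.

For $p=2$, the variety $\Sym^2(P\times\A^a)$ is the union of $P\times\A^a\times(\A^a/\pm1)$ and of a vector bundle of rank $2a$ over $\Sym^2P\smallsetminus P$. The first piece lies in $\mathcal Q(a+1)$ as before. Let $\dim P>0$, the other case being trivial. Then $\Sym^2P\smallsetminus P$ is the complement in $\mathrm{Hilb}^2P$ of a projective bundle over $P$. The map from $\mathrm{Hilb}^2P$ to the Grassmannian of lines is a projectivized bundle of rank $3$ over the variety $F$ of lines in $P$, and an isomorphism elsewhere. So we need only $M(F)\{1\}\in\mathcal Q(0)$. This motive is a summand of $M^c$ of the variety of pairs of distinct orthogonal points of $P$. The complement of that variety in $P\times P$ consists of the diagonal and of an affine bundle over $P$, and we are done.
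\end{proof}

\begin{prop}\label{prop:wilson}
If $E\in\Sigma^{4,2}\veff$ is admissible, so is $\Omega^\infty E$.
\end{prop}

\begin{proof}
The object $[\Omega^\infty E]$ is unchanged if we localize $E$ at $p$. It is also unchanged if we replace $E$ by $E/E'$ with $E'\in\Sigma^{q+1,q}\veff$. Indeed, $\Omega^\infty(E/E')$ is the homotopy quotient of $\Omega^\infty E$ by $\Omega^\infty E'$, and $[\Omega^\infty E']=0$.

\emph{Generators.} Let $W=\Omega^\infty(\MGL\wedge T^a\wedge P_+)$ with $a\geq2$. The slice tower of $\MGL$ and Lemmas \ref{lem:EM} and \ref{lem:sym} give $[W]\in\mathcal T$. We show that its weights are $\leq0$. The space $W$ is a retract of $\Omega^\infty(\MGL\wedge P'_+)$ for an isotropic quadric $P'$ of positive dimension, which we point. By \cite{EHKSY}, the latter is the group completion of the motivic localization of the stack $\mathcal M$ of finite syntomic schemes with a map to $P'$. The stack $\mathcal M$ is motivically a filtered colimit of smooth schemes, namely of Weil restrictions of $P'$ along the universal families over the smooth schemes $\mathrm{Hilb}^{\mathrm{lci}}_d(\A^l)$.

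As in \cite{BEHKSY}, the group completion is obtained by inverting the base point. To see this, let $Z\to P'$ be a section of $\mathcal M$ over a henselian local scheme. As $Z$ is semilocal, it maps into an affine space in $P'$ containing the base point, so we may deform the map to be constant. Embed $Z$ in $\A^l$ with ideal $I$, and lift a basis of $I/I^2$ to $f_1,\ldots,f_l$. Add to $f_i$ a high power of a monic polynomial in $x_i$ that lies in $I$. Then $V(f_1,\ldots,f_l)=Z\sqcup Z'$ is finite, and it deforms linearly to a disjoint union of points.

By the group completion theorem, applied on stalks, $[W]$ is a retract of a filtered colimit of objects $[V_+]$ with $V$ smooth. Being compact, it is a retract of one of them.

\emph{Modules.} Let $M\in\mathcal T$ be $2$-connective, with weights in $[-s,0]$. We claim that $[\Omega^\infty M]$ lies in $\mathcal T$ and has weights $\leq0$. For $s=0$ this follows from the case of generators. In general $M=\fib(M^0\to M')$, where $M^0$ is in the heart of $\mathcal T$ and $M'\in\mathcal T$ has weights in $[1-s,0]$. Both are $2$-effective and $2$-connective. We conclude by Lemma \ref{lem:EM} and induction.

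\emph{Spectra.} Let $\mathcal I\in\Sigma^{1,1}\veff$ be the fiber of the unit of $\MGL$, and let $E_l$ be the cofiber of $\mathcal I^{\wedge l}\wedge E\to E$. Then $[\Omega^\infty E]=[\Omega^\infty E_q]$. We have $E_1=\MGL\wedge E$ and
\[
E_{l+1}=\fib\big(E_l\to\Sigma^{1-l}\MGL\wedge(\Sigma\mathcal I)^{\wedge l}\wedge E\big).
\]
The module $\MGL\wedge\Sigma\mathcal I$ is a sum of modules $T^a\wedge\MGL$ with $a\geq1$, finitely many for each $a$. So the previous step applies to $E_1$ and to the targets with $l\geq1$. Lemma \ref{lem:EM} finishes the proof.
\end{proof}

\subsection{A tower of infinite loop spaces}

For $Y\in O(S^{4,2})$, define a tower of spaces under $Y$ by
\[
Y_0=*,\qquad E^i=\Sigma^\infty(Y_i/Y),\qquad Y_{i+1}=\fib(Y_i\to\Omega^\infty E^i).
\]

\begin{lem}\label{lem:tower}
We have $Y_i\in O(S^{4,2})$ and $\Sigma^{-1}E^i\in\Sigma^{4,2}\veff$, and the fiber $F_i$ of $Y\to Y_i$ is $(i+1)$-connected. If $Y$ is admissible, so is $\Sigma^{-1}E^i$.
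\end{lem}

\begin{proof}
Assume the claims on $Y_i$ and $F_i$. Then $Y_i/Y\in O(S^{4,2})$ is $(i+2)$-connected, which gives the claims on $E^i$ and $Y_{i+1}$. The space $F_{i+1}$ is the fiber of the composite
\[
F_i\to\Omega(Y_i/Y)\to\Omega^\infty\Sigma^{-1}E^i.
\]
Both maps have $(i+2)$-connected fibers, the first by the motivic Blakers--Massey theorem \cite{AF} and the second by \eqref{eqn:freud}.

If $Y$ is admissible, so is $Y_1=\Omega^\infty\Sigma^\infty Y$, by Proposition \ref{prop:wilson}. For $i\geq1$, the map $Y_i\to Y_1$ gives a retraction of $\Sigma^\infty Y\to\Sigma^\infty Y_i$. So $E^i$ is a summand of $\Sigma^\infty Y_i$. By induction, Proposition \ref{prop:wilson} and Lemma \ref{lem:EM} show that $E^i$ and $Y_{i+1}$ are admissible. Finally, $\Sigma^{-1}E^0=\Sigma^\infty Y$.
\end{proof}

Let $\Gamma Y$ be the space of sections of the motivic space $Y$ over $\Spec\R$, viewed also as a constant motivic space.

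\begin{lem}\label{lem:rigid}
For $Y\in O(S^{4,2})$, the map $\Gamma Y\to\re Y$ is an isomorphism on homology modulo every prime.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the henselization of a smooth scheme at a real point. A motivic spectrum of the form $E/p$ has the same sections over $\mathcal O$ as over $\R$ \cite{AD}. Induction along the tower shows that the fiber of $Y(\mathcal O)\to\Gamma Y$ has uniquely divisible homotopy groups. So the map of presheaves $\Gamma Y\to Y$ is a mod $p$ homology equivalence on each such $\mathcal O$. These rings are a conservative family of points for the topology of \'etale families that are surjective on real points. The presheaf $U\mapsto C^*(U(\R),\Z/p)$ is a hypersheaf for that topology, and the lemma follows.
\end{proof}

\subsection{The stable comparison}

Set $X=\Sph^n$ and $\Pi=\Gamma(\Sigma\Sph^3\wedge\Sph^{n-4})$. Lemmas \ref{lem:pfister}, \ref{lem:join} and \ref{lem:rigid} give a motivic map $\Pi\to X$ such that $\Pi\to X(\R)\simeq X(\C)$ is a homology equivalence modulo every prime. Let $K$ be its cofiber. The spectrum $K/p$ is the cofiber of a map $S^n/p\to X/p$, so it is compact. Its real realization vanishes, so $\rho=[-1]$ is nilpotent on it \cite{Bac18}. Its complex realization vanishes, so $K\wedge V_+$ has no \'etale cohomology modulo $p$ for any smooth $V$.

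\begin{lem}\label{lem:high}
If $V$ is smooth, then $H^{*,w}(K\wedge V_+,\Z/p)=0$ for $w\geq q+\dim V$. If $E$ is $q$-effective, then $\map(K,E/p)=0$.
\end{lem}

\begin{proof}
For odd $p$ the groups are \'etale cohomology groups, by the norm residue theorem. For $p=2$, that theorem identifies the cofiber of $\tau\colon\Z/2(w-1)\to\Z/2(w)$ with $\mathcal H^w[-w]$, where $\mathcal H^w$ is the sheaf of \'etale cohomology. On varieties of dimension $<w$ the map $\rho\colon\mathcal H^w\to\mathcal H^{w+1}$ is invertible, since the corresponding sheaves over $\C$ vanish. As $\rho$ is nilpotent on $K/2$, we get $H^*(K\wedge V_+,\mathcal H^w)=0$ in our range. So there too motivic cohomology is \'etale, hence zero.

For the second claim, compactness reduces us to $E=\gm^{\wedge q}\wedge V_+$. Nilpotence of $\rho$ then lets us replace $E/p$ by Tate twists of $E/(p,\rho)$. A bounded below spectrum modulo $(p,\rho)$ is slice complete over $\R$ (\cite[\S5]{BEO}, \cite[Proposition 5.2]{BH}). The slices in question are built from the $M(V')\{w\}/p$, with $V'$ smooth projective and $w\geq q$. We conclude by duality and the first claim.
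\end{proof}

For a motive $M$, let $C(M)$ be the sum over $w\in\Z$ of the cofibers of the maps from $\map(M,\Z/p\{w\})$ to its \'etale version. Thus $\pi_tC(M)$ concerns the bidegrees $(a,w)$ of \emph{Chow degree} $2w-a=t$.

\begin{lem}\label{lem:chow}
If $j=1$ or $p=2$, then $\pi_tC(\Ro_j)=0$ for $t>j-3$.
\end{lem}

\begin{proof}
For $j=1$ we compare $\Z/p[\tau]$ with $\Z/p[\tau^{\pm1}]$, and $\tau$ has Chow degree $2$. Let $j\geq2$, and let $\mathcal X$ be the motive of the \v Cech nerve of $P_{2^j}$. There is a triangle \cite{Voe2}
\[
\Ro_j\to\mathcal X\xrightarrow{\mu}\mathcal X\{2^{j-1}-1\}[1],
\]
so it suffices to treat $\mathcal X$. Its \'etale cohomology is $\Z/2[\rho,\tau^{\pm1}]$. Its motivic cohomology was computed by Orlov, Vishik and Voevodsky (see \cite[\S3]{Vis}, \cite[\S3]{Yag}). It is the sum of $\Z/2[\rho,\tau]$ and of the free $\Z/2[\rho]$-module on the classes
\[
\mu^l\,\mathsf Q_I\gamma,\qquad l\geq0,\quad I\subset\{0,\ldots,j-2\}.
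\]
Here $\gamma$ has bidegree $(j,j-1)$, $\mathsf Q_I$ is a product of Milnor operations, and $\mu=\mathsf Q_0\cdots\mathsf Q_{j-2}\gamma$.

The \'etale image of $\mu$ is not zero, since $\Ro_j$ has bounded \'etale cohomology. Milnor operations preserve $\tau$-power torsion, so every generator has non-zero \'etale image. By bidegrees, the image of $\mu^l\mathsf Q_I\gamma$ is the monomial of Chow degree $j-2-|I|-l$ in which $\tau$ has exponent $-1-\sum_{i\in I}2^i-2^{j-1}l$. Each negative exponent occurs exactly once. So the comparison map is injective, and it is onto in Chow degrees $\geq j-2$.
\end{proof}

\begin{prop}\label{prop:stable}
If $E$ is an admissible spectrum, then $[\Sigma^tK,E/p]=0$ for $t\geq0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:high} and the tower $(E_l)$ used in Proposition \ref{prop:wilson}, we may replace $E$ by an object of $\mathcal T$ of weights $\leq0$, and then by a generator. By duality, we must show that
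\[
\Phi(V)=\bigoplus_w\map(K\wedge V_+,\Sigma^{2w,w}\MGL/p)
\]
has no homotopy in degrees $\geq0$ when $V$ is a point or a quadric. Isotropic quadrics split into points and anisotropic quadrics, so we may ignore them.

Say that a smooth projective $V$ has \emph{height} $\leq j$ if its motive is a sum of twists of $\Ro_1,\ldots,\Ro_j$. In that case $M(X\times V)$ is an extension of such a sum by the desuspension of another, by the Gysin triangle. Assume $j=1$ or $p=2$. Lemma \ref{lem:chow} gives $\pi_tC(M(K\wedge V_+))=0$ for $t>j-2$. Since \'etale cohomology vanishes,
\begin{equation}\label{eqn:bound}
H^{*,*}(K\wedge V_+,\Z/p)\ \text{ is concentrated in Chow degrees $\leq j-3$.}
\end{equation}
The slices of $\MGL/p$ are sums of Tate twists of $H\Z/p$, and finitely many contribute in each weight by Lemma \ref{lem:high}. So the same bound holds for $\Phi(V)$. This settles height $1$. It also settles odd $p$, where $\Phi(V)$ is a summand of $\Phi(V_\C)$.

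Let $p=2$ and argue by induction on $j\geq2$. Let $v_i$ be the cobordism class of $P_{2^i+1}$, a quadric of dimension $2^i-1$. The $v_i$ with $i\geq1$ belong to a set of polynomial generators of the Lazard ring modulo $2$. Multiplication by $v_i$ on $\Phi(V)$ is a pullback followed by a pushforward, so it factors through $\Phi(V\times P_{2^i+1})$. This product has height $\leq i+1$. By induction, $v_1,\ldots,v_{j-2}$ act as zero on $\pi_t\Phi(V)$ for $t\geq0$.

Suppose that the top non-zero homotopy group of $\Phi(V)$ has degree $t\geq0$. Each successive cofiber of a $v_i$ then raises the top degree by one. So $\Phi(V)/(v_1,\ldots,v_{j-2})$ has non-zero homotopy in degree $t+j-2$. But the slices of $\MGL/(2,v_1,\ldots,v_{j-2})$ are again sums of Tate twists of $H\Z/2$ \cite{Hoy}. This contradicts \eqref{eqn:bound}.

It remains to treat $V=\Spec\R$. Now all the $v_i$ act as zero in degrees $\geq0$. The groups $H^{a,w}(K,\Z/2)$ vanish for $a<0$ and for $w\geq q$, so they lie in Chow degrees $<2q$. The same argument applies with $v_1,\ldots,v_{2q}$.
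\end{proof}

\subsection{The unstable comparison}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
All maps are pointed. Let $D=\Sigma^{-1}E^i$ be a layer of the tower of $Y$, and set $W_d=\Omega^\infty(D/d)$ for $d\geq1$. The spaces $\Gamma W_d$ and $\re W_d$ are simply connected, with homotopy groups killed by $d^2$. By Lemma \ref{lem:rigid} they are equivalent. Hence $[\Sigma^s\Pi,W_d]=\pi_{n+s}(\re W_d)$, and restriction along $\Pi\to X$ is real realization. Proposition \ref{prop:stable} gives $[K,W_d]=0$. Passing to the colimit $W=\Omega^\infty(D\wedge\Q/\Z)$, we find that
\begin{equation}\label{eqn:layer}
[X,W]\to\pi_n(\re W)\ \text{ is injective},\qquad [X,\Omega W]\to\pi_{n+1}(\re W)\ \text{ is onto}.
\end{equation}

Rationalization preserves fiber sequences of simply connected motivic spaces \cite{AFH2}. Set $Y'_i=Y_i\times_{(Y_i)_\Q}Y_\Q$. Then $Y_0'=Y_\Q$, the space $Y'_{i+1}$ is the fiber of a map $Y'_i\to W$, and $Y\to Y_i'$ has $i$-connected fiber.

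Let $\alpha\in\pi_n(\re Y)$ differ by a torsion element from the realization of $\xi\colon X\to Y$. We construct maps $\xi_i\colon X\to Y_i'$ realizing the image of $\alpha$. The space $\re(Y_\Q)$ is simply connected with uniquely divisible homology, so the image of $\xi$ serves as $\xi_0$. Given $\xi_i$, the obstruction to lifting it lies in $[X,W]$. It has trivial realization, because $\alpha$ comes from $\re Y$. So it vanishes by \eqref{eqn:layer}. The realization of a lift differs from the image of $\alpha$ by an element coming from $\pi_{n+1}(\re W)$. By \eqref{eqn:layer} we can correct this difference by the action of $[X,\Omega W]$.

For $i>n$, the map $\xi_i$ lifts to $Y$, since $X$ has dimension $n$. The map $\pi_n(\re Y)\to\pi_n(\re Y_i')$ is then injective, so the lift realizes $\alpha$.
\end{proof}

\section{Homotopy classes in Wood's range}\label{sec:final}

In the first two subsections we assume that $4\leq N\leq m<n<2N$.

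\subsection{A motivic Kahn--Priddy map}

Let $\mathbb J^{N-2}\simeq\Proj^{N-2}$ be the variety of idempotent matrices $e$ of rank one and size $N-1$. The formula $(\lambda,e)\mapsto1+(\lambda-1)e$ defines a pointed map $\gm\wedge\mathbb J^{N-2}_+\to\mathrm{GL}_{N-1}$. This group acts on the suspension $T^{N-1}$. Subtracting the identity from the action, we obtain
\[
\delta\colon\gm\wedge\Proj^{N-2}_+\wedge T^{N-1}\to T^{N-1}.
\]
Let $Z$ be the cofiber of the composite of $\delta$ with $T^{N-1}\to\Theta_N$. It is a cofiber extension of $T^N\wedge\Proj^{N-2}_+$ by $\Theta_N$, and it maps to $\Theta_N/T^{N-1}=\Sigma\Sph^{N-1}$. So $Y=Z\wedge\Sph^{m-N}$ is admissible and lies in $O(S^{4,2})$. Lemma \ref{lem:join} provides a map $Y\to\Sph^m$.

\begin{lem}\label{lem:KP}
Every torsion element of $\pi_n(S^m)$ is the image of a torsion element of $\pi_n(\re Y)$.
\end{lem}

\begin{proof}
As $\re\Theta_N$ is contractible, $\re Y\to S^m$ is, up to sign, a suspension of $\re\delta$. Thus $\re Y=S^m\vee\Sigma^m\RP^{N-2}$. The map has degree $\pm2$ on the first summand. This accounts for the odd torsion, since the torsion classes in our range are suspensions. On the second summand, the map is the restriction of the stable map $\lambda\colon\RP^\infty\to S^0$ defined by reflections.

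The torsion of $\pi_n(S^m)$ injects into the stable stem of degree $s=n-m\leq N-1$. The group $\pi_n(\Sigma^m\RP^{N-2})$ is stable and finite. By the Kahn--Priddy theorem \cite{KP}, a $2$-primary torsion class $\alpha$ is stably $\lambda\beta$ with $\beta\in\pi_s^{\mathrm{st}}(\RP^\infty)$. We must compress $\beta$ to $\RP^{N-2}$. The only obstruction arises for $s=N-1$, that is $(n,m)=(2N-1,N)$, and it is the mod $2$ Hurewicz image of $\beta$. If this image were non-zero, $\mathrm{Sq}^N$ would detect $\lambda\beta$. But a torsion class has Hopf invariant zero.
\end{proof}

\subsection{A map of Hopf invariant two}

\begin{lem}\label{lem:hopf}
There is a pointed motivic map $\Sph^{2N-1}\to\Sph^N$ whose realization generates $\pi_{2N-1}(S^N)$ modulo torsion.
\end{lem}

\begin{proof}
For $N=4,8$ take the Hopf map. Otherwise, by Adams' theorem, we need Hopf invariant $\pm2$. Use coordinates $(y,z)\in\A^N\times\A^N$ and set $t=|y|^2$. A solution of
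\begin{equation}\label{eqn:conic}
f^2+(1-t)(a_1^2+a_2^2)=1
\end{equation}
gives, for $t\neq0$, a point $(f,(a_1+a_2J)s_y(z))$ of $\Sph^N$. Take
\[
f=\frac{t^2+t-1}{t^2-t+1},\qquad a_1=\frac{2t}{t^2-t+1},\qquad a_2=0.
\]
Since $t\,s_y$ is polynomial, we get a morphism on the open set $t^2-t+1\neq0$. On real points it is the Hopf construction on $(y,z)\mapsto s_y(z)$, which has Hopf invariant $\pm2$.

Over $\C(t)$ the surface \eqref{eqn:conic} is $Q_2$, so our solution is joined to $(1,0,0)$ by a chain of affine lines. This chain is defined on a punctured Zariski neighborhood of one root of $t^2-t+1$ in $\A^1_\C$. Hence our morphism is null-homotopic on the overlap of a Nisnevich square pulled back from $\A^1$. Gluing it to a constant map gives the required motivic map. Gluing of this kind goes back to \cite{BS}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first show that every $\alpha\in\pi_n(S^m)$ is polynomial. This is trivial for $n<m$. For $n=m$, every degree is realized by a polynomial self-map, by \cite[Theorem 1]{Wood} in odd dimensions and \cite[Theorem 1.1]{QT} in even ones. For $(n,m)=(3,2)$, compose the Hopf map with self-maps of $S^3$.

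There remains the case $4\leq m<n<2N$. By Theorem \ref{thm:repr}, it suffices to realize $\alpha$ by a motivic map $\Sph^n\to\Sph^m$. If $\alpha$ is torsion, this follows from Lemma \ref{lem:KP} and Theorem \ref{thm:comp}. If not, then $(n,m)=(2N-1,N)$. Lemma \ref{lem:hopf} gives a map
\[
Y\vee\Sph^{2N-1}\to\Sph^N,
\]
whose source is admissible and lies in $O(S^{4,2})$ by Lemma \ref{lem:pfister}. The class $\alpha$ is the image of $\beta+d\iota$, where $\beta\in\pi_n(\re Y)$ is torsion and $\iota$ is the class of the second summand. A polynomial self-map of $\Sph^{2N-1}$ of degree $d$ realizes $d\iota$. By Theorem \ref{thm:comp}, $\beta+d\iota$ is realized as well.

Finally, let $f\colon S^n\to S^m$ be smooth, and let $f_0$ be a polynomial map homotopic to $f$. Lifting a smooth homotopy along $\SO(m+1)\to S^m$, we write $f=g\cdot f_0$ with $g\colon S^n\to\SO(m+1)$ smooth and null-homotopic. By Proposition \ref{prop:weier}, $g$ is a limit of polynomial maps $g_l$. The polynomial maps $g_l\cdot f_0$ converge to $f$. \qed

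\end{document}
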